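\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\md}[1]{\left\|#1\right\|_1}

\title{Tight Bounds for Decentralized Routing\\ in Uniform Small-World Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Kleinberg's small world model, every node of the torus $\Z_n^D$ receives $k$ directed long range links, drawn from a distribution that looks the same from all nodes. A decentralized algorithm must deliver a message while seeing only the links of nodes it has visited. For $k=1$, Kleinberg's distribution and greedy routing give delivery time $O(\log^2 n)$, and Dietzfelbinger and Woelfel proved that no isotropic distribution makes greedy routing faster.

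We determine the best delivery time when both the distribution and the algorithm may be chosen freely. For every fixed $D\ge1$ and all $1\le k\le\log n$ it is
\[
\Theta\Bigl(\frac{\log n\cdot\log\log\log n}{k}+\frac{\log n}{\log(k+1)}\Bigr).
\]
In particular, with one link per node the optimum is $\Theta(\log n\cdot\log\log\log n)$: the $\log^2 n$ barrier can be broken, but logarithmic time is impossible. On the ring, the optimum is attained by an isotropic distribution. For $D\ge2$ we show that isotropy forces every decentralized algorithm to take $\Omega(\log^2 n/k)$ steps.

The main result follows from matching bounds for an online subset sum game, in which a player steers a point of an abelian group to zero by accepting or rejecting random increments.
\end{abstract}

\section{Introduction}

Kleinberg~\cite{Kle} introduced his small world model to explain how short paths can be found in a network that nobody sees in full. A $D$-dimensional lattice of side length $n$ provides the \emph{local contacts} of each node. In addition, each node has $k$ random directed links to \emph{long range contacts}. A \emph{decentralized algorithm} knows the lattice, the position of the target, and the links of all nodes that the message has visited. It knows nothing about the remaining links. Suppose a contact at distance $r$ is chosen with probability proportional to $r^{-D}$. Then the \emph{greedy} algorithm, which always moves to the contact nearest to the target, needs $O(\log^2 n/k)$ expected steps for $k\le\log n$.

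Kleinberg's distribution is \emph{uniform}: all nodes choose the offsets of their links independently and by the same rule. It is also \emph{isotropic}: the probability of an offset depends only on its length. Uniformity means that no node needs a special role, and this made the model attractive for peer-to-peer overlays~\cite{ADS,MBR}. Outside this model, logarithmic delivery time at constant degree can be obtained by imitating a butterfly or a de Bruijn graph, as in Viceroy~\cite{MNR}, Koorde~\cite{KK} and Papillon~\cite{AMM}.

How fast can decentralized routing be in a uniform network? Most work on this question fixes the greedy algorithm and varies the distribution. Kleinberg's analysis is tight for his own distribution~\cite{BFKK,MN}. For general distributions in one dimension, nearly tight lower bounds were proved by Aspnes, Diamadi and Shah~\cite{ADS} and by Giakkoupis and Hadzilacos~\cite{GH}. Tight ones followed for the line~\cite{DRWW} and the ring~\cite{DW09}. Dietzfelbinger and Woelfel~\cite{DW13}, whose paper is our starting point, then proved the bound $\Omega(\log^2 n)$ for $D\ge2$, constant $k$, and every isotropic distribution. They left the case of growing $k$ open. All these bounds concern greedy routing. For arbitrary algorithms and distributions, the only lower bound known to us is the counting bound $\Omega(\log n/\log(k+1))$; see~\cite{ADS}.

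A second line of work keeps Kleinberg's distribution and varies the algorithm. Routes become shorter if nodes may inspect the links of other nodes free of charge~\cite{FGP,MNW,MN}. With such awareness and some extra local links, Zeng, Hsu and Wang~\cite{ZHW} obtain $O(\log n\log\log n)$ hops. Lebhar and Schabanel~\cite{LS} and Giakkoupis and Schabanel~\cite{GS} construct paths of nearly logarithmic or logarithmic length, but the search for them still visits on the order of $\log^2 n$ nodes. We know of no earlier uniform network of constant degree in which a search inspects $o(\log^2 n)$ nodes.

\subsection{Results}

We optimize over the distribution and the algorithm together. For fixed $D\ge1$ and $1\le k\le\log n$, the optimal expected delivery time on the torus $\Z_n^D$ is of order
\begin{equation}\label{eq:opt}
T^*(n,k)=\frac{\log n\cdot\log\log\log n}{k}+\frac{\log n}{\log(k+1)}
\end{equation}
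(Theorem~\ref{thm:routing}). The upper bound holds for every source and target, with $k$ independent links per node and no lookahead. The lower bound holds for a random source and target. It allows the $k$ links of a node to be dependent, and it lets the algorithm return to visited nodes for free.

So uniformity has a price, and at constant degree this price is a factor of order $\log\log\log n$. A uniform network can meet the counting bound if and only if
\[
k=\Omega(\log\log\log n\cdot\log\log\log\log n).
\]

For $D=1$ our distribution is isotropic. The $\log^2 n$ bound for the ring is therefore a limitation of greedy routing, and not of the networks. For $D\ge2$, isotropy is itself an obstacle. Under any isotropic distribution, every decentralized algorithm needs $\Omega(\log^2\md{s-t}/k)$ expected steps between any nodes $s,t$ at distance at most $n/4$ (Theorem~\ref{thm:iso}). This extends the torus bound of~\cite{DW13} to all algorithms and all $k$.

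As usual in this model, we count steps and do not charge for local computation. Our distribution is obtained by the probabilistic method, and our algorithm uses the history of the message.

\subsection{The Proof Technique}

Like~\cite{DW13}, we reduce routing to a one-player game. In our \emph{offer game} the player is repeatedly offered a random increment, which she must accept or reject at once. She wants to bring her position to zero.

Here is a first way to beat $\log^2 n$. Let $L=\log n$, and offer $-2^j$ for a random $j<L$; these are the link lengths of Chord~\cite{Chord}. Put a token on each one-bit of the position, and accept exactly those offers that remove a token. By the coupon collector bound this takes $O(L\log L)$ rounds, most of which are spent waiting for the last few tokens.

To shorten the wait, we let a token be removed by any increment from a cluster of $\sigma$ increments. This is $\sigma$ times faster, but it leaves an error, which we write as $2^{O(\sigma)}$ new tokens. We can afford this once the density of tokens is exponentially small in $\sigma$. The cluster size can then double every $O(L)$ rounds, and the game ends after $O(L\log\log L)$ rounds. The difficulty is to find $O(L)$ increments that satisfy all the required relations, spread the new tokens evenly, and still represent every position.

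The lower bound shows that no distribution does better. We blur the position by adding independent noise, and we track the information that is left. If the noise minimizes a certain potential, this information decays at most at a prescribed exponential rate. We apply this fact at $\Theta(\log\log L)$ noise levels. Each level uses up $\Omega(L)$ entropy, while a period of $L$ rounds can supply only $O(L)$ entropy to all levels together. Minimizing over an auxiliary summand is an idea familiar from additive combinatorics~\cite{Pet,GGMT}. We handle the conditioning on success by relative entropy, in the manner of Marton~\cite{Mar}.

Section~\ref{sec:game} analyzes the game, and Section~\ref{sec:routing} transfers the results to routing. We write $\log$ for the binary logarithm and $\ln$ for the natural one, and $y_+=\max\{y,0\}$. Entropies are in nats. The group, and likewise $n$, is always assumed to be sufficiently large.

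\section{The Offer Game}\label{sec:game}

Let $G$ be a finite abelian group, let $L=\ln|G|$, and let $\mu$ be a distribution on $G$. In a round of the game, a player at position $x$ is shown an \emph{offer} $g\sim\mu$ that is independent of the past. She either accepts it and moves to $x+g$, or rejects it and stays at $x$. Let $V_\mu(x)$ be the least expected number of rounds in which she can get from $x$ to $0$.

If $V_\mu$ is finite, the optimality equation is $V_\mu(x)=1+\E\min\{V_\mu(x),V_\mu(x+g)\}$, that is,
\begin{equation}\label{eq:bellman}
\E\bigl(V_\mu(x)-V_\mu(x+g)\bigr)_+=1\qquad\text{for }x\ne0 .
\end{equation}
It is then optimal to accept exactly the offers that decrease $V_\mu$.

\subsection{The main theorems}

\begin{theorem}\label{thm:lower}
For every finite abelian group $G$ and every distribution $\mu$ on $G$,
\[
\frac1{|G|}\sum_{x\in G}V_\mu(x)=\Omega(L\log\log L),
\]
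with an absolute implied constant.
\end{theorem}

In the upper bound we also control the number of accepted offers. This is needed for networks with $k$ links per node.

\begin{theorem}\label{thm:upper}
Let $G=\Z_p$ for a prime $p$, and let $1\le k\le 2L$ be an integer. There are a distribution $\mu$ on $G$ and a randomized strategy with a stopping rule such that, from every starting position,
\begin{enumerate}
\item[(a)] the strategy stops at $0$ with probability at least $1/2$;
\item[(b)] the expected number of offers is $O\bigl(L\log\log L+kL/\log(k+1)\bigr)$;
\item[(c)] the expected number of accepted offers is $O\bigl(L/\log(k+1)\bigr)$.
\end{enumerate}
\end{theorem}

Taking $k=1$ and repeating the strategy until it succeeds gives $\max_xV_\mu(x)=O(L\log\log L)$. So Theorem~\ref{thm:lower} is tight. We prove it in the next two subsections, and Theorem~\ref{thm:upper} in the three after that.

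\subsection{The information lost in one round}

A sum of random elements of $G$ is understood to have independent summands unless a joint law is specified. Put
\[
h(X;Z)=H(X+Z)-H(Z).
\]
This is the mutual information between $X$ and $X+Z$. The data processing inequality gives the well-known submodularity property~\cite{KV}
\begin{equation}\label{eq:sub}
0\le h(X;Z+Y)\le h(X;Z).
\end{equation}

Fix an integer $M\ge2$, and let $\omega$ be uniform on $\{0,\dots,M-1\}$. Define
\[
\Gamma(Z)=\sum_{g\in G}\mu(g)\,h(\omega g;Z).
\]
Each term $h(\omega g;Z)$ lies in $[0,\ln M]$, and hence so does $\Gamma(Z)$. By~\eqref{eq:sub}, $\Gamma(Z+Y)\le\Gamma(Z)$.

The next lemma bounds the effect of one round on $h$. It allows the offer to be slightly biased, because we will later condition on the player's success. We write $P_X$ for the law of $X$ and $\KL$ for relative entropy.

\begin{lemma}\label{lem:step}
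Let $x,g\in G$ and $\alpha\in\{0,1\}$ have any joint law. Let $x'=x+\alpha g$ and $\varepsilon=\KL(P_{x,g}\,\|\,P_x\otimes\mu)$. Then for every independent $Z$,
\[
h(x;Z)-h(x';Z)\le\Gamma(Z)-\Gamma(Z+x)+\eta(\varepsilon),
\]
where $\eta(\varepsilon)=\varepsilon+3\sqrt{\varepsilon}\,\ln M+(3+\ln M)/M$.
\end{lemma}

\begin{proof}
Take $\omega$ independent of everything else, and let $W=x+Z+\omega g$. We estimate $H(W\mid g)$ from both sides. By Pinsker's inequality, $P_{x,g}$ and $P_x\otimes\mu$ have total variation distance at most $\sqrt\varepsilon$.

\emph{From above.} The variable $\omega'=(\omega-\alpha)\bmod M$ is uniform and independent of $(x,g,\alpha,Z)$, and
\[
W=x'+Z+\omega'g-\mathbf 1\{\omega<\alpha\}\,Mg .
\]
The indicator equals $1$ with probability at most $1/M$, so its entropy is at most $(1+\ln M)/M$. Given $g$, the variables $x'$, $Z$ and $\omega'g$ are independent. Thus~\eqref{eq:sub} yields
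\[
H(x'+Z+\omega'g\mid g)\le H(x'+Z\mid g)+\sum_{u\in G}P_g(u)\,h(\omega u;Z).
\]
Replacing $P_g$ by $\mu$ changes the sum by at most $\sqrt\varepsilon\ln M$. Hence
\begin{equation}\label{eq:above}
H(W\mid g)\le H(x'+Z)+\Gamma(Z)+\sqrt\varepsilon\ln M+(1+\ln M)/M .
\end{equation}

\emph{From below.} By the chain rule,
\begin{equation}\label{eq:chain}
H(W\mid g)=H(x+Z\mid g)+\ln M-H(\omega\mid W,g).
\end{equation}
Here $H(x+Z\mid g)\ge H(x+Z)-\varepsilon$, since $I(x+Z;g)\le I(x;g)\le\varepsilon$. Let a star mark quantities computed with $P_x\otimes\mu$ in place of $P_{x,g}$. The starred version of~\eqref{eq:chain} says that
\[
\ln M-H^*(\omega\mid W,g)=\Gamma(Z+x).
\]
Consider the conditional distribution $\pi(\omega\mid W,g)=(1-1/M)P^*(\omega\mid W,g)+1/M^2$, where $P^*(\cdot\mid W,g)$ is chosen arbitrarily if it is undefined. The function $-\ln\pi$ has values in $[0,2\ln M]$. Therefore
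\[
H(\omega\mid W,g)\le\E[-\ln\pi]\le\E^*[-\ln\pi]+2\sqrt\varepsilon\ln M\le H^*(\omega\mid W,g)+2/M+2\sqrt\varepsilon\ln M .
\]
Substituting in~\eqref{eq:chain} gives
\[
H(W\mid g)\ge H(x+Z)+\Gamma(Z+x)-\varepsilon-2/M-2\sqrt\varepsilon\ln M .
\]
Together with~\eqref{eq:above}, this proves the lemma.
\end{proof}

\subsection{Proof of the lower bound}

Let $\bar V$ be the average in Theorem~\ref{thm:lower}; we may assume it is finite. Put $\tau=\lfloor L/16\rfloor$ and $B=\lceil2\bar V/\tau\rceil$. Play the deterministic optimal strategy from a uniform position $x_0$, with offers $g_1,g_2,\dots$ and positions $x_1,x_2,\dots$. By Markov's inequality, $x_{B\tau}=0$ with probability at least $1/2$. \emph{From now on we condition on this event.}

The conditioned law of $(x_0,g_1,\dots,g_{B\tau})$ has relative entropy at most $\ln2$ with respect to the original product law. Let $\varepsilon_t=\KL(P_{x_{t-1},g_t}\,\|\,P_{x_{t-1}}\otimes\mu)$. Since $x_{t-1}$ is a function of $x_0,g_1,\dots,g_{t-1}$, the chain rule and the convexity of relative entropy give
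\begin{equation}\label{eq:kl}
H(x_0)\ge L-1,\qquad\sum_{t=1}^{B\tau}\varepsilon_t\le1 .
\end{equation}
Write $X_b=x_{b\tau}$. Let $S_{b,j}$ be a sum of $j$ independent copies of $X_b$, and let $H_b(j)=H(S_{b,j})$. By~\eqref{eq:sub}, the function $H_b$ is nondecreasing and concave. Its values lie in $[0,L]$.

\begin{lemma}[Main Lemma]\label{lem:scale}
For every integer $K$ with $16\le K\le L^{1/8}$,
\[
\frac L2-1\le\sum_{b=0}^{B-1}\Bigl(H_b(K^3)-H_b(K)+\frac{2L}K\Bigr).
\]
\end{lemma}

\begin{proof}
Let $M=K^4$ and $\lambda=2(\ln M)/L\le1/2$. Define the potential
\[
\Phi(Z)=H(Z)+\Gamma(Z)/\lambda .
\]
We construct random elements $Z_B,Z_{B-1},\dots,Z_0$ such that
\begin{align}
h(X_b;Z_b)&\le L/K^3 &&(b\le B),\label{eq:inv1}\\
\Phi(Z_b)&\le\Phi(Z_{b+1})+H_b(K^3)-H_b(K)+2L/K &&(b<B).\label{eq:inv2}
\end{align}
We start with $Z_B=0$. It satisfies~\eqref{eq:inv1} because $X_B=0$, and $\Phi(Z_B)\le L/2$.

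Given $Z_{b+1}$, let $Z$ minimize $\Phi$ among all independent sums $Z_{b+1}+Y$. A minimizer exists by compactness. For any independent $x$, the sum $Z+x$ is also a candidate. So $\Phi(Z+x)\ge\Phi(Z)$, which means
\[
\Gamma(Z)-\Gamma(Z+x)\le\lambda\,h(x;Z).
\]
Lemma~\ref{lem:step} now gives, for every $t$,
\begin{equation}\label{eq:gronwall}
(1-\lambda)\,h(x_{t-1};Z)\le h(x_t;Z)+\eta(\varepsilon_t).
\end{equation}
We iterate this over $b\tau<t\le(b+1)\tau$. By~\eqref{eq:kl} and the Cauchy--Schwarz inequality, $\sum_t\sqrt{\varepsilon_t}\le\sqrt L/4\le L/(4M)$ on this range. Hence, using $K\ge16$,
\[
\sum_t\eta(\varepsilon_t)\le(2+\ln M)\frac LM\le\frac L{K^3}.
\]
Also $(1-\lambda)^{-\tau}\le e^{2\lambda\tau}\le K$, and $h(X_{b+1};Z)\le L/K^3$ by~\eqref{eq:sub} and~\eqref{eq:inv1}. It follows that
\begin{equation}\label{eq:epoch}
h(X_b;Z)\le2L/K^2 .
\end{equation}

Set $Z_b=Z+S_{b,K^3}$. By~\eqref{eq:sub} and concavity,
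\[
h(X_b;Z_b)\le H_b(K^3+1)-H_b(K^3)\le L/K^3,
\]
which is~\eqref{eq:inv1}. To bound $H(Z_b)-H(Z)$, add the $K^3$ copies of $X_b$ one at a time. By~\eqref{eq:sub} and~\eqref{eq:epoch}, the first $K$ copies add at most $2L/K$ to the entropy. By~\eqref{eq:sub} again, the others add at most $H_b(K^3)-H_b(K)$. Since $\Gamma(Z_b)\le\Gamma(Z)$ and $\Phi(Z)\le\Phi(Z_{b+1})$, we obtain~\eqref{eq:inv2}.

Finally, $\Phi(Z_0)\ge H(Z_0)\ge H(X_0)\ge L-1$. Summing~\eqref{eq:inv2} over $b$ proves the lemma.
\end{proof}

Add up the inequalities of Lemma~\ref{lem:scale} for $K=16,16^3,16^9,\dots$, as long as $K\le L^{1/8}$. There are $r=\Theta(\log\log L)$ such values. For each $b$, the differences $H_b(K^3)-H_b(K)$ telescope to at most $L$, and the terms $2L/K$ sum to less than $L$. Thus $r(L/2-1)\le2BL$. We conclude that $B=\Omega(\log\log L)$ and
\[
\bar V\ge(B-1)\tau/2=\Omega(L\log\log L).
\]
This proves Theorem~\ref{thm:lower}.\qed

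\subsection{The increments}

We turn to Theorem~\ref{thm:upper}, so now $G=\Z_p$. For integers $R$ and $\ell$, put
\[
J=2^R,\qquad\Omega=\bigl(\Z_J\times\{0,1\}^{2J}\bigr)^{2R}\times\{1,\dots,\ell\},\qquad d=|\Omega|,\qquad m=2RJd .
\]
Choose $R$ as large as possible subject to $2RJ(J4^J)^{2R}\le L$. Then choose $\ell$ so that $35L\le m\le36L$. We have
\begin{equation}\label{eq:param}
RJ=\Theta(\log L),\qquad R=\Theta(\log\log L).
\end{equation}
For $z\in\Omega$ and $1\le a\le2R$, the $a$-th component $z_a$ consists of a \emph{shift} in $\Z_J$ and a \emph{string} of $2J$ bits.

A \emph{site} is a triple $(a,z,w)$ with $1\le a\le2R$, $z\in\Omega$ and $0\le w<J$. It lies in \emph{layer} $a$ and in \emph{cell} $(a,z)$. There are $m$ sites. For $w>0$, let $\low(w)$ be the largest power of two dividing $w$, and let $w^-=w-\low(w)$. The edges $\{w,w^-\}$ form the binomial tree on $\{0,\dots,J-1\}$. Every dyadic interval, that is, every set $\{j2^i,\dots,(j+1)2^i-1\}$, spans a subtree.

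For $0<w<J$ we define an $\Omega\times\Omega$ matrix $A_{a,w}$. Its entry $A_{a,w}(z,z')$ is nonzero exactly if
\begin{itemize}
\item $z$ and $z'$ agree in all components other than the $a$-th;
\item the shift of $z'_a$ is the shift of $z_a$ plus $w$; and
\item the strings of $z_a$ and $z'_a$ agree outside their first $4\,\low(w)$ bits.
\end{itemize}
In that case the entry is $(-1)^{y\cdot y'}$, where $y$ and $y'$ are the first $4\,\low(w)$ bits of the two strings. So $A_{a,w}$ is the tensor product of a permutation matrix and a Hadamard matrix of order $16^{\low(w)}$. Each row and column has $16^{\low(w)}$ nonzero entries, and $4^{-\low(w)}A_{a,w}$ is orthogonal.

To each site we assign a vector $v(a,z,w)\in\Z^{\{1,\dots,2R\}\times\Omega}$. Let $v(a,z,0)$ be the unit vector with index $(a,z)$. For $w>0$, let
\begin{equation}\label{eq:rel}
v(a,z,w)=v(a,z,w^-)+\sum_{z'\in\Omega}A_{a,w}(z,z')\,v(a+1,z',w^-),
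\end{equation}
where $v(2R+1,\cdot,\cdot)=0$. Despite these relations, the vectors have exponentially many subset sums, and this lets them represent all of $\Z_p$.

\begin{lemma}\label{lem:span}
There is a homomorphism $\phi\colon\Z^{\{1,\dots,2R\}\times\Omega}\to\Z_p$ such that every element of $\Z_p$ is the sum of $\phi(v(a,z,w))$ over some set of sites.
\end{lemma}

\begin{proof}
Call the coordinates $\{r\}\times\Omega$ \emph{block} $r$. Let $\nu(w)\le R$ be the number of one-bits of $w$. Induction on $\nu(w)$ in~\eqref{eq:rel} shows that $v(a,z,w)$ vanishes in all blocks beyond $a+\nu(w)$. It also shows that if $a+\nu(w)\le2R$, then block $a+\nu(w)$ of $v(a,z,w)$ is row $z$ of the matrix $O_{a,w}$, where
\[
O_{a,0}=I,\qquad O_{a,w}=A_{a,w}\,O_{a+1,w^-}.
\]
Note that $4^{-w}O_{a,w}$ is orthogonal.

By the Gilbert--Varshamov bound, there is a code $\mathcal C\subseteq\{0,1\}^\Omega$ with minimum distance at least $d/4$ and $|\mathcal C|\ge2^{d/6}$. Choose a codeword $c_{r,w}$ for every $R<r\le2R$ and $0\le w<J$, and form the subset sum
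\[
\sum_{r,w,z}c_{r,w}(z)\,v\bigl(r-\nu(w),z,w\bigr).
\]
Different choices $c,c'$ give different sums. To see this, take the largest $r$ at which they differ, and for this $r$ the largest $w$. Block $r$ of the difference of the two sums is
\[
\sum_{u\le w}(c_{r,u}-c'_{r,u})\,O_{r-\nu(u),u}.
\]
The term $u=w$ has Euclidean norm at least $4^w\sqrt d/2$. The other terms have total norm at most $\sum_{u<w}4^u\sqrt d<4^w\sqrt d/3$. So the difference is nonzero.

We have found a set $\mathcal A$ of at least $2^{RJd/6}=2^{m/12}>p^2$ subset sums. By~\eqref{eq:rel}, $\md{v(a,z,w)}\le17^w\le m$. The entries of all subset sums are therefore at most $m^2<p/2$ in absolute value, and the elements of $\mathcal A$ remain distinct modulo $p$.

Choose $\phi$ and $c\in\Z_p$ uniformly and independently. The values $\phi(y)+c$, for $y\in\mathcal A$, are uniform and pairwise independent. By Chebyshev's inequality, they miss a given element of $\Z_p$ with probability at most $p/|\mathcal A|<1/p$. So for some choice they miss none, and then $\phi(\mathcal A)=\Z_p$.
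\end{proof}

\subsection{The strategy}

Fix $\phi$ as in Lemma~\ref{lem:span}, and call $\phi(v(a,z,w))$ the \emph{value} of the site $(a,z,w)$. The player keeps \emph{tokens} on the sites, each with a sign $\pm1$. She maintains the invariant that her position is the signed sum of the values under the tokens. By Lemma~\ref{lem:span}, she can start with positive tokens only, at most one per site. She wants to remove them all.

Let $\beta=\lceil\frac12\log(k+1)\rceil$. Partition the sites arbitrarily into $m'=\lceil m/\beta\rceil$ \emph{bundles} of size at most $\beta$. The distribution $\mu$ produces each of the following two kinds of offer with probability $1/2$.
\begin{itemize}
\item A \emph{bundle offer} is labeled by a uniform bundle and a uniform subset of it. The increment is minus the sum of the values in the subset.
\item A \emph{site offer} is labeled by a uniform site and a uniform sign $\xi$. The increment is $-\xi$ times the value of the site.
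\end{itemize}
We may assume that the player sees the label, since she can sample it from its conditional law given the increment.

\paragraph{Stage 1.} This stage lasts $2km'$ rounds. The player accepts a bundle offer if its subset is exactly the nonempty set of occupied sites in that bundle, and she removes these tokens. She rejects all other offers. At most $m'$ offers are accepted. A given bundle stays occupied with probability at most $\exp(-k2^{-\beta})\le e^{-\sqrt k/3}$. So the expected number of remaining tokens is at most $me^{-\sqrt k/3}$.

\paragraph{Stage 2.} Now all bundle offers are rejected. The player attaches artificial arrival times to the site offers, according to a Poisson process of rate $64m$ that starts at time $0$. The offers for the $2m$ pairs of a site and a sign then form independent Poisson processes of rate $32$.

For $i\ge0$, \emph{phase $i$ of layer $a$} is the time interval $[R+2a+i,\;R+2a+i+1)$. Thus each layer runs two phases behind the previous one. Put
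\[
\sigma_i=2^{\min\{i,R\}},\qquad b_i=\sigma_0+\dots+\sigma_{i-1},\qquad b_0=0 .
\]
During phase $i$ of its layer, a cell is divided into \emph{clusters}, namely the dyadic intervals of $\sigma_i$ values of $w$. Before phase $0$, clusters are single sites. Note that clusters only merge as time goes on.

An offer with site $(a,z,w')$ and sign $\xi$ is accepted if and only if the current cluster of this site holds a token of sign $\xi$. The player removes one such token, from the site $(a,z,w)$ with least $w$. To restore the invariant, she must add tokens that represent
\[
\xi\bigl(v(a,z,w)-v(a,z,w')\bigr).
\]
This vector is a signed sum of the differences $v(a,z,u)-v(a,z,u^-)$ over the edges $\{u,u^-\}$ on the tree path from $w$ to $w'$. The path stays inside the cluster. Following~\eqref{eq:rel}, for each of these edges and each $z'$ with $A_{a,u}(z,z')\ne0$, she puts one token of the appropriate sign on the site $(a+1,z',u^-)$. In the last layer, $a=2R$, no tokens are created.

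The player stops at time $t^*=6R+\lceil\ln(2m)/J\rceil$. By~\eqref{eq:param}, $t^*=O(R)$.

\subsection{The tokens die out}

Fix the outcome of Stage 1, and let Stage 2 run forever for the purpose of the analysis. Only finitely many tokens ever appear, because each removal creates boundedly many, all in the next layer. No token is created before time $R$.

Every token that is present at time $R$ or later comes from a \emph{source} of its site. There are two types of source, and for each source we write $F$ for the total number of tokens it delivers.
\begin{itemize}
\item The \emph{initial source} of a site has $F=1$ if the site still holds its token at time $R$, and $F=0$ otherwise.
\item Each nonzero entry $A_{a,u}(z,z')$ with $a<2R$ defines a \emph{channel} from the cell $(a,z)$ to the site $(a+1,z',u^-)$. If $F>0$, let $I$ be the last phase of layer $a$ in which the channel is used. Then $\low(u)<\sigma_I$, and in particular $I\ge1$.
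\end{itemize}

\begin{lemma}\label{lem:indep}
Fix a cell. The histories of all sources of its sites, and the offers made to the cell after time $R$, are mutually independent.
\end{lemma}

\begin{proof}
An initial source depends only on the offers made to its own site before time $R$. Now consider the channels into a cell $(a+1,z')$. A cell $(a,z)$ has at most one such channel, because the shifts of $z_a$ and $z'_a$ determine $u$. The cells that have one agree with $z'$ outside component $a$, so they have distinct components $z_a$. Channels out of layers before $a$ do not change component $a$. Hence the history of $(a,z)$ is determined by the offers made to the cells $(a'',z'')$ with $a''\le a$ and $z''_a=z_a$. All these sets of offers are disjoint.
\end{proof}

Let $\gamma=e^{-R}$ and $\theta_a=2R+1-a$. For a set $Q$ of sites, let $N(Q)$ be the sum of $F$ over all sources of sites in $Q$. We write $\E[Y;\mathcal B]$ for $\E[Y\mathbf 1_{\mathcal B}]$.

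\begin{lemma}\label{lem:tokens}
The following hold for every layer $a$.
\begin{enumerate}
\item[(i)] The expected total number of tokens delivered by channels to any one site of the layer is at most $\gamma$.
\item[(ii)] Let $i\ge1$, let $Q$ be a cluster of phase $i$, and let $\mathcal B$ be the event that $Q$ holds a token at some time during this phase. Then
\[
\E\bigl[e^{\theta_aN(Q)};\mathcal B\bigr]\le\gamma e^{-8b_i}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $a$. Put $\theta=\theta_a+1=\theta_{a-1}$. We first bound the sources of a fixed site in layer $a$. Its initial source satisfies
\begin{equation}\label{eq:init}
\E[e^{\theta F};F>0]\le e^{2R+1}e^{-32R}\le\gamma .
\end{equation}

For $a=1$ there are no channels. For $a>1$, consider a channel that belongs to the edge $\{u,u^-\}$, and fix $j\ge0$. Let $Q'$ be the cluster of $u$ in the sending cell during phase $j+1$. Suppose $I=j+1$. Then $Q'$ holds a token during that phase. Moreover, each token sent through the channel was caused by the removal of a different token from $Q'$, so $F\le N(Q')$. By (ii) for layer $a-1$,
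\[
\E[e^{\theta F};I=j+1]\le\gamma e^{-8b_{j+1}}.
\]
Only channels with $\low(u)<\sigma_{j+1}$, and hence $\low(u)\le\sigma_j$, can have $I=j+1$. The receiving site and $\low(u)$ determine $u$. So the number of these channels is at most $\sum_{2^l\le\sigma_j}16^{2^l}\le2\cdot16^{\sigma_j}\le e^{4\sigma_j}$. As $b_{j+1}=b_j+\sigma_j$, the channels into the site satisfy
\begin{equation}\label{eq:chan}
\sum_{\text{channels}}\E[e^{\theta F};I=j+1]\le\gamma e^{-8b_j-4\sigma_j}.
\end{equation}
The right-hand sides sum to at most $\gamma$ over $j\ge0$. Since $F\le e^{\theta F}$, this proves (i). Together with~\eqref{eq:init}, it also shows that
\begin{equation}\label{eq:prod}
\prod_{\text{sources of }Q}\E e^{\theta F}\le e^{2\gamma\sigma_i}\le e^{\sigma_i}.
\end{equation}

We now prove (ii). Assign a \emph{date} to every source with $F>0$: an initial source has date $0$, and a channel has date $I-1$. Because of the lag between layers, a source of date $j$ delivers all its tokens before phase $j$ of layer $a$ begins.

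For a site $w\in Q$ and a sign $\xi$, let $S_{w,\xi,j}$ count the offers of sign $\xi$ made to the current cluster of $w$ during phases $j,\dots,i-1$. It is a Poisson variable with mean $32(b_i-b_j)_+$, so
\begin{equation}\label{eq:serv}
\E e^{-S_{w,\xi,j}}\le e^{-16(b_i-b_j)_+}.
\end{equation}
Suppose $\mathcal B$ occurs, and take a token that is in $Q$ during phase $i$. Let $w$ be its site, $\xi$ its sign, and $j$ the date of its source. This token was present throughout phases $j,\dots,i-1$. So every offer counted by $S_{w,\xi,j}$ removed a token from $Q$, and $S_{w,\xi,j}\le N(Q)$. This also holds for $j\ge i$, where the count is zero. Consequently,
\[
e^{\theta_aN(Q)}\,\mathbf 1_{\mathcal B}\le\sum_{w\in Q}\ \sum_{\xi=\pm1}\ \sum_{j\ge0}\ \sum_{\text{sources of }w}\mathbf 1\{\text{the source has date }j\}\;e^{\theta N(Q)}\,e^{-S_{w,\xi,j}}.
\]
By Lemma~\ref{lem:indep}, the expectation of each term factors. Apply~\eqref{eq:init} or~\eqref{eq:chan} to the distinguished source, \eqref{eq:prod} to the other sources, and~\eqref{eq:serv} to the offers. We get
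\[
\E\bigl[e^{\theta_aN(Q)};\mathcal B\bigr]\le2\sigma_ie^{\sigma_i}\gamma\Bigl(e^{-16b_i}+\sum_{j<i}e^{-8b_j-16(b_i-b_j)}+\sum_{j\ge i}e^{-8b_j-4\sigma_j}\Bigr).
\]
For $j<i$ we have $b_i-b_j\ge\sigma_{i-1}\ge\sigma_i/2$. Each of the two sums is dominated by a geometric series of ratio $e^{-8}$. So the three terms in the parentheses are at most $1$, $2$ and $2$ times $e^{-8b_i-4\sigma_i}$, respectively. Since $10\sigma_ie^{-3\sigma_i}\le1$, part (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
At time $t^*$, every layer is in a phase $i\ge R+\ln(2m)/J$. Its clusters are then whole cells, and $b_i\ge J(i-R)\ge\ln(2m)$. By Lemma~\ref{lem:tokens}(ii), a given cell holds a token with probability at most $1/(2m)$. So with probability at least $1/2$ there are no tokens, and the position is $0$. This is (a).

The expected number of offers is $2km'+O(mt^*)$, which gives (b).

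Each offer accepted in Stage 2 removes a token. By Lemma~\ref{lem:tokens}(i), the expected number of accepted offers in both stages is at most $m'+me^{-\sqrt k/3}+\gamma m$. By~\eqref{eq:param}, $\gamma=e^{-R}=O(1/(R2^R))=O(1/\log L)$. Since $k\le2L$, this gives (c).
\end{proof}

\section{Application to Decentralized Routing in Small-World Graphs}\label{sec:routing}

\subsection{Decentralized routing on a torus}

Fix $D\ge1$; all constants may depend on $D$. The base graph is the torus $\Z_n^D$, and $\md x$ is the distance from $0$ to $x$ in it. A \emph{uniform augmentation with $k$ links} is given by a distribution on $k$-tuples of offsets in $\Z_n^D$. Every node $u$ independently draws a tuple $(g_1,\dots,g_k)$ and receives directed links to $u+g_1,\dots,u+g_k$. Loops and parallel links are allowed. The augmentation is \emph{isotropic} if, for each $i$, $\Pr[g_i=g]$ depends only on $\md g$.

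A decentralized algorithm knows the distribution, the source $s$ and the target $t$. It learns the links of a node when the message visits that node. In each step it sends the message to a local or long range contact of the current node. It may use random bits. These can be fixed for each pair $(s,t)$ without increasing the expected number of steps. Our lower bounds hold even if a step may lead to a contact of \emph{any} visited node. Recall $T^*(n,k)$ from~\eqref{eq:opt}.

\begin{theorem}\label{thm:routing}
Let $D\ge1$ and $1\le k\le\log n$.
\begin{enumerate}
\item[(a)] Under every uniform augmentation with $k$ links, every decentralized algorithm takes $\Omega(T^*(n,k))$ expected steps when $s$ and $t$ are independent and uniformly random.
\item[(b)] There are a uniform augmentation with $k$ independent, identically distributed links and a decentralized algorithm that takes $O(T^*(n,k))$ expected steps for all $s$ and $t$. For $D=1$, the augmentation is isotropic.
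\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:iso}
Let $D\ge2$, $k\ge1$ and $1\le\md{s-t}\le n/4$. Under every uniform isotropic augmentation with $k$ links, every decentralized algorithm takes $\Omega(\log^2\md{s-t}/k)$ expected steps from $s$ to $t$.
\end{theorem}

By translation, we assume $t=0$ from now on.

\subsection{From routing to the game}

Given a uniform augmentation, let $\mu$ be the law of the offset of a uniformly chosen edge among the $k+2D$ edges that leave a node. Local edges are included. The next lemma shows that memory and backtracking give no advantage over the offer game for $\mu$.

\begin{lemma}\label{lem:pot}
Let $U\colon\Z_n^D\to[0,\infty)$ satisfy $U(0)=0$ and $\E_{g\sim\mu}(U(x)-U(x+g))_+\le1$ for all $x\ne0$. Then every decentralized algorithm takes at least $U(s)/(k+2D)$ expected steps from $s$ to $0$.
\end{lemma}

\begin{proof}
Let $s=u_0,u_1,\dots$ be the visited nodes, and let $T$ be the first index with $u_T=0$. We may assume $\E T<\infty$. Let $\Psi_j$ be the minimum of $U$ over $s$ and all contacts of $u_0,\dots,u_{j-1}$. Then $\Psi_0=U(s)$, $\Psi_T=0$, and $U(u_j)\ge\Psi_j$.

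Condition on the history up to the choice of $u_j$, and suppose $j<T$. If $u_j$ was visited before, then $\Psi_{j+1}=\Psi_j$. Otherwise its links are independent of the history, and
\[
\Psi_j-\Psi_{j+1}\le\sum_{\text{contacts $y$ of }u_j}\bigl(U(u_j)-U(y)\bigr)_+ .
\]
The right-hand side has conditional expectation at most $k+2D$. Summing over $j<T$ gives $U(s)\le(k+2D)\,\E T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:routing}(a)]
The function $V_\mu$ is finite, because $\mu$ gives positive weight to all local offsets. By~\eqref{eq:bellman}, Lemma~\ref{lem:pot} applies with $U=V_\mu$. Averaging over $s$ and using Theorem~\ref{thm:lower} gives the bound $\Omega(\log n\cdot\log\log\log n/k)$. Moreover, at most $(k+2D+1)^j$ nodes are within $j$ hops of any source. So a random target requires $\Omega(\log n/\log(k+1))$ expected steps.
\end{proof}

\subsection{From the game to routing}

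In a network, a rejected offer cannot be redrawn: the message has to move to a node whose links are still unused. We make room for this by spreading the positions of the game along the ring.

\begin{proof}[Proof of Theorem~\ref{thm:routing}(b)]
Let $q=\lceil\sqrt{\log n}\,\rceil$, and choose a prime $p$ with $q^6\le n/p\le2q^6$. Then $k\le2\ln p$. Let $\mu$ now be the distribution on $\Z_p$ from Theorem~\ref{thm:upper}. For $y\in\{0,\dots,p-1\}$, define the \emph{anchor} $\iota(y)=\lfloor ny/p\rfloor\in\Z_n$. Consecutive anchors are between $q^6$ and $2q^6$ apart, and
\begin{equation}\label{eq:anchor}
\iota(y+g)-\iota(y)-\iota(g)\in\{0,1\}\pmod n\qquad\text{for }y,g\in\Z_p .
\end{equation}

Each link points in one of the $2D$ axis directions, chosen uniformly. With probability $1/2$ it moves by $\iota(g)$ in this direction, where $g\sim\mu$. Otherwise it moves by a uniform element of $\{q,q^2,\dots,q^5\}$. This distribution is symmetric, and hence isotropic if $D=1$. The algorithm may act as if it saw these random choices, since it can sample them conditionally on the offset.

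The message corrects its $D$ coordinates one after another. We describe the procedure for one coordinate, and identify the line along which it moves with $\Z_n$.

\emph{Reaching an anchor.} Unless it starts at an anchor, the message first moves forward to the next one. Suppose it is at an odd distance past the previous anchor and at least $q$ before the next. Let $q^j$, with $1\le j\le5$, be the largest of the five powers that does not overshoot. The message follows the first link of the node if that link moves forward by $q^j$. In all other cases it makes a local step forward. Each trial succeeds with probability at least $1/(20D)$, and each power is used at most $2q$ times. So this part takes $O(q)=O(T^*)$ expected steps.

\emph{Playing the game.} The message now makes \emph{stops} numbered $j=0,1,\dots$, as long as $2j<q^6$. At stop $j$ it is at the node $\iota(y)+2j$, where $y$ is the current position in the game. These nodes are all distinct. They lie at even distance past their anchors, so their links have not been used before.

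If $y=0$, the message walks back $2j$ steps and is done. Otherwise it goes through the $k$ links in order. Each forward link of the first type, with displacement $\iota(g)$, is presented to the strategy as the offer $g$. As soon as an offer is accepted, the remaining links are ignored and the message follows the accepted one. By~\eqref{eq:anchor}, at most three local steps then lead to the next stop $\iota(y+g)+2(j+1)$. If no offer is accepted, two local steps lead to the next stop.

The offers presented in this way are independent with law $\mu$, and each examined link is an offer with probability $1/(4D)$. Consider one run of the strategy. At every stop but the last, either an offer is accepted or $k$ links are examined. By Theorem~\ref{thm:upper}(b),(c) and Wald's identity, the expected number of stops in a run is at most some integer $\Lambda=O(T^*)$.

Abort a run after $4\Lambda$ stops. After an unsuccessful run, start a new one at the next stop, from the current game position. Each run succeeds with probability at least $1/2-1/4$, whatever happened before. So the expected total number of stops is $O(T^*)$. Each stop costs at most six steps, including the walk back.

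Since $q^6\ge\log^3n$ and $\Lambda=o(\log^2n)$, there is room for at least $3\log n$ runs. They all fail with probability at most $1/n$. In that case the message walks to $0$ along local edges, which adds $O(1)$ to the expectation.

Finally, the procedure never uses the links of the node at which it ends. The line for the next coordinate meets each earlier line at most in that line's end node. So the analysis applies to each of the $D$ coordinates.
\end{proof}

\subsection{Isotropic links in higher dimensions}

Let $D\ge2$. Spheres in the torus are small both near their center and near its antipode. To treat the two cases alike, we measure positions by $\langle x\rangle=\md{2x}$, which is symmetric and satisfies the triangle inequality. Put $n'=\lfloor n/2\rfloor$. For an offset $g$ with $\md g=r$, define $\rho=\rho(g)=1+\min\{r,Dn'-r\}$.

\begin{lemma}\label{lem:geo}
Let $g$ be uniform on the sphere of radius $r\le Dn'$ around $0$. Then $\langle g\rangle\le D\rho$. Moreover, $\Pr[\langle x+g\rangle\le y]=O(y/\rho)$ for all $x\in\Z_n^D$ and $y\ge1$.
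\end{lemma}

\begin{proof}
We have $\langle g\rangle\le2r$ and $\langle g\rangle\le Dn-2r\le D+2(Dn'-r)$. This gives the first claim.

The condition $\langle x+g\rangle\le y$ leaves at most $6y$ values for each coordinate of $g$. On the sphere, the first $D-1$ coordinates determine the last one up to sign. So at most $2(6y)^{D-1}$ points of the sphere satisfy the condition.

The sphere contains every solution of $a_1+\dots+a_D=r$ in $\{0,\dots,n'\}^D$. There are $\Omega(\rho^{D-1})$ of these. Indeed, by the symmetry $a_i\mapsto n'-a_i$ we may assume $r\le Dn'/2$. There is always a solution, and any integers $a_1,\dots,a_{D-1}$ within $r/D^2$ of $r/D$ extend to one. The probability in question is therefore at most $\min\{1,O((y/\rho)^{D-1})\}=O(y/\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
The distribution $\mu$ of Lemma~\ref{lem:pot} is a mixture of uniform distributions on spheres; the local edges contribute the sphere of radius $1$. For $j\ge0$, let
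\[
f_j(x)=\min\bigl\{1,(2^{-j}\langle x\rangle-1)_+\bigr\},\qquad
\beta_j=\E_{g\sim\mu}\sqrt{\min\{\rho/2^j,\,2^j/\rho\}}\;>0 .
\]
Summing two geometric series gives $\sum_j\beta_j\le7$. This inequality plays the part of the probability budget in~\cite{DW13}.

Fix $x$ with $2^i\le\langle x\rangle<2^{i+1}$, and let $\Delta_j=\E(f_j(x)-f_j(x+g))_+$. For $j>i$ we have $\Delta_j=0$. For $j\le i$, condition on $\md g$. The decrease of $f_j$ is at most $\min\{1,\langle g\rangle/2^j\}$, and it vanishes unless $\langle x+g\rangle<2^{j+1}$. By Lemma~\ref{lem:geo}, its conditional expectation is $O(\min\{\rho/2^j,2^j/\rho\})$. If $j\le i-2$, a decrease also requires $D\rho\ge\langle g\rangle\ge2^{i-1}$, and then $\sqrt{2^j/\rho}=O(2^{(j-i)/2})$. Hence there is a constant $C$ such that
\[
\Delta_j\le C\,2^{(j-i)/2}\beta_j\qquad\text{for all }j\le i .
\]
It follows that $U=\frac1{4C}\sum_jf_j/\beta_j$ satisfies the hypothesis of Lemma~\ref{lem:pot}. At points with $\langle x\rangle=0$ this is trivial, since $U(x)=0$.

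Since $\md s\le n/4$, we have $\langle s\rangle=2\md s$. With $i=\lfloor\log\langle s\rangle\rfloor$, the Cauchy--Schwarz inequality gives
\[
U(s)\ge\frac1{4C}\sum_{j<i}\frac1{\beta_j}\ge\frac{i^2}{28C}.
\]
Lemma~\ref{lem:pot} completes the proof.
\end{proof}

\section{Conclusion}

We determined, up to a constant factor, the optimal delivery time of decentralized routing on uniformly augmented tori, in every fixed dimension and for up to $\log n$ links per node. With one link per node it is $\Theta(\log n\cdot\log\log\log n)$. Among isotropic distributions, the optimum is the same on the ring. It is $\Theta(\log^2 n)$ for $D\ge2$, where Kleinberg's distribution and greedy routing are therefore jointly optimal.

Two questions remain. Lemma~\ref{lem:span} is an existence statement, and we do not know how to find the initial tokens in time polylogarithmic in $n$. Can the optimal bound be attained by an explicit distribution with efficient local computation? Second, our lower bounds are for directed links, as in Kleinberg's model. Do they persist when a node also sees, and may use, its incoming links?

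\end{document}
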